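\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cals}{\mathcal{S}}
\newcommand{\Zin}{Z_{\mathrm{in}}}

\begin{document}

\title[Prescribing the finite quotients of a dense linear group]
{Prescribing the finite quotients\\ of a dense linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-congruence finite quotients of a finitely generated
Zariski dense subgroup of $\SL(n,\Z)$ can be prescribed. If $n$ exceeds an
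absolute constant, then for every finitely generated recursively presented
group $L$ there is a thin subgroup of $\SL(n,\Z)$ with profinite completion
$\SL(n,\widehat{\Z})\times\widehat{L}$. We deduce a characterization of the
sets of odd degrees in which a dense group can have alternating quotients.
In particular, there is a finitely generated linear group whose finite
quotients are not computable.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a finitely generated Zariski dense subgroup of $\SL(n,\Z)$,
$n>2$. By strong approximation \cite[Window~9]{LubotzkySegal}, the closure
of $H$ in $\SL(n,\widehat{\Z})$ is open. Detinko, Flannery, and Hulpke
\cite{DFH} turned this into an algorithm, which finds all congruence
quotients of $H$ from a generating set.

The other finite quotients of $H$ matter too. For example, in
\cite[Section~5]{DFH} an alternating quotient is the evidence given that
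certain dense groups are \emph{thin}, i.e., of infinite index. The gap
between the two kinds of quotient is measured by the \emph{congruence kernel}
\[
C(H)=\ker\bigl(\widehat{H}\rightarrow\SL(n,\widehat{\Z})\bigr),
\]
where $\widehat{H}$ is the profinite completion. This kernel is trivial when
$H$ has finite index \cite{BMS}, and it is enormous when $H$ is free. One
would like to know what lies in between, and whether the algorithms of
\cite{DFH} have a counterpart that describes all finite quotients of $H$.

A finitely generated linear group has solvable word problem, so it is
recursively presented. We show that in large degree the finite quotients of
any recursively presented group can be installed beside the congruence
quotients, and nothing else need appear.

\begin{theorem}\label{main}
Let $n\geq 10^{10}$, let $\Delta$ be a subgroup of finite index in
$\SL(n,\Z)$, and let $L$ be a finitely generated recursively presented group.
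Then there are a finitely generated thin subgroup $H$ of $\Delta$ and a
homomorphism $\psi\colon H\rightarrow L$ such that $h\mapsto(h,\psi(h))$
induces an isomorphism
\[
\widehat{H}\;\cong\;\widehat{\Delta}\times\widehat{L}.
\]
In particular, $H$ has the same congruence quotients as $\Delta$, and
$C(H)\cong\widehat{L}$.
\end{theorem}

The degree does not depend on $L$. Thus every finite group is a congruence
kernel in one fixed degree, as are $\widehat{\Z}$ and the completion of the
Grigorchuk group. A set of odd integers $k\geq5$ is the set of degrees of the
non-abelian simple alternating quotients of some finitely generated dense
group precisely when its complement is recursively enumerable. Hence there is
a single $H$, surjecting modulo every integer, for which no algorithm decides
whether $\Alt(k)$ is a quotient. Dong and Rauzy \cite[Theorem~3]{DongRauzy}
proved that no one algorithm computes the marked finite quotients of all
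finitely generated linear groups. They asked whether failure can occur for an
individual group \cite[Problem~6]{DongRauzy}, and our result shows that it
can. Another consequence is that thin groups realize every subgroup growth
type, from $m^{\log m}$ upwards, that a recursively presented group has.

The closest earlier work concerns direct products. Platonov and Tavgen
\cite{PT} found proper finitely generated subgroups of a product of two free
groups with the same profinite completion as the product. Bass and Lubotzky
\cite{BL} carried this over to products of lattices, and Bridson and Grunewald
\cite{BG} obtained finitely presented examples. Fibre products have been used
to import recursion theory into linear groups since Mihailova
\cite{Mihailova}. Such subgroups do not have simple Zariski closure. We glue
many Platonov--Tavgen groups together inside $\GL(n,\Z)$. The gluing pattern
forces the defining relations of $\GL(n,\Z)\times L$ to hold in every finite
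quotient, with Higman's embedding theorem supplying the infinitely many
relations of $L$. Thinness comes from a positivity argument for reflections in
the manner of Tits and Vinberg \cite{Vinberg}. Convex cones are used to
combine linear groups in \cite{DGK} as well, although no result from there is
needed.

Section~\ref{2} has two lemmas on groups without finite quotients. In
Section~\ref{3} we define the matrices that we use, and in Section~\ref{4} the
gluing pattern. Then $H$ is constructed and its finite quotients are
determined in Section~\ref{5}. Section~\ref{6} completes the proof of
Theorem~\ref{main}, and Section~\ref{7} gives the applications.

Our conventions are as follows. We put $\Gamma=\GL(n,\Z)$, acting on row
vectors from the right. The free group on a set $C$ is $F(C)$, and $|w|$ is
word length. We fix non-trivial generators $x_1,\ldots,x_d$ of $L$, and write
$F$ for the free group on these symbols. The \emph{matrix} of an element of
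$\Gamma\times F$ or $\Gamma\times L$ is its first component. A matrix $g$
\emph{fixes} a linear form $\alpha$ if $\alpha(vg)=\alpha(v)$ for all $v$.

\section{Groups without finite quotients}\label{2}

Call a group $Q$ \emph{invisible} if it is finitely presented, has no
non-trivial finite quotient, and $H_2(Q,\Z)=0$. Then $Q$ is perfect and its
central extensions split. A free product of finitely many invisible groups is
invisible. Bridson \cite[Theorem~A]{Bridson} constructed an invisible group
$U$ containing every finitely presented group. By Higman's theorem
\cite{Higman}, $U$ contains every finitely generated recursively presented
group.

The first lemma is a standard use of small cancellation; compare
\cite[Sections~3 and~7]{BL}.

\begin{lemma}\label{quotient}
Let $G=U*U*U$ and $k\geq1$. Let $(a_1,a_2)$ and $(a_1',a_2')$ be pairs of
elements of infinite order, the members of each pair lying in two different
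free factors. Then there is a homomorphism from $G$ to an invisible group $Q$
such that the image of each pair generates $Q$, and the kernel has no
non-trivial element of syllable length at most $k$.
\end{lemma}
\begin{proof}
Take a finite generating set of $G$ made up of elements of the factors. For
each generator $g$, impose a relator
$g\,a_1a_2^{j_1}a_1a_2^{j_2}\cdots a_1a_2^{j_l}$, and a similar one in
$a_1',a_2'$. Choose the exponents so that the powers of $a_2$ and $a_2'$ that
occur are, up to inversion, distinct from each other and from $a_1,a_1'$.
Pieces then have bounded length, so $C'(1/6)$ holds for large $l$. Every
non-trivial element of the normal closure contains more than half of a relator
\cite[Theorem~V.9.3]{LyndonSchupp}, and so has length greater than $k$ if $l$
is large.

The quotient $Q_0$ is finitely presented and has no non-trivial finite
quotient. Its universal central extension $Q$ is therefore invisible
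\cite[(7.2)]{BL}. Since central extensions of $G$ split, $G\rightarrow Q_0$
lifts to $Q$. A subgroup of the perfect group $Q$ that maps onto $Q_0$ is all
of $Q$.
\end{proof}

The next result is due to Platonov and Tavgen \cite{PT}; see also
\cite[Section~6]{BL}. We include a proof because our two factors differ.

\begin{lemma}\label{fibre}
Let $F_1,F_2$ be free groups of finite rank with surjections onto an invisible
group $Q$, and let $P\leq F_1\times F_2$ be the fibre product. Then $P$ is
finitely generated, $P$ lies in no proper subgroup of finite index, and every
homomorphism from $P$ to a finite group extends to $F_1\times F_2$.
\end{lemma}
\begin{proof}
Let $N_i$ be the kernel of $F_i\rightarrow Q$. Each $N_i$ is finitely
generated as a normal subgroup, which gives the first claim. The second holds
because $P\geq N_1\times N_2$ and $Q\times Q$ has no non-trivial finite
quotient.

Let $\pi$ map $P$ to a finite group, and put $T_i=\pi(N_i)$ and
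$K_i=N_i\cap\ker\pi$. Then $K_i\unlhd F_i$, and $F_i/K_i$ is an extension of
$T_i$ by $Q$. The outer action of $Q$ on $T_i$ is trivial, so the centralizer
of $T_i$ is a central extension of $Q$. This splits, and
$F_i/K_i\cong T_i\times Q$. Thus $\pi|_{N_i}$ extends to
$\sigma_i\colon F_i\rightarrow T_i$. Since $T_1$ and $T_2$ commute,
$\sigma_1\sigma_2$ is a homomorphism on $F_1\times F_2$. It agrees with $\pi$
on a subgroup of finite index in $P$ containing $N_1\times N_2$, and hence on
$P$.
\end{proof}

\section{A system of reflections}\label{3}

\subsection{Nodes and alphabets}

The \emph{nodes} are the elements of $\Z/250\Z$. For a node $p$ and
$i\in\{0,1,2\}$, the $i$th \emph{circuit} at $p$ is the cyclic sequence
\[
(p_0,\ldots,p_5)=(p,\ p+1+i,\ p+10,\ p+30,\ p+70,\ p+85+i).
\]
A pair of distinct nodes is \emph{distant} if they are non-consecutive members
of a circuit. The pairs $\{p_0,p_1\}$ and $\{p_0,p_5\}$ are \emph{outgoing} at
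$p_0$. The pair $\{0,100\}$ is \emph{special}, and all remaining pairs are
\emph{ordinary}.

Distant pairs have differences $10$, $27$--$30$, $55$--$57$, $60$, $67$--$70$,
$75$--$77$, $84$. Outgoing pairs have differences $1$--$3$, $85$--$87$. The
other consecutive pairs of a circuit have differences $7$--$9$, $20$, $40$,
$15$--$17$. So the four kinds of pair do not overlap, and each pair
$\{p_1,p_2\},\ldots,\{p_4,p_5\}$ is ordinary and determines $p_0$ and its own
position in the circuit. A node forms an ordinary pair with all but at most
$48$ nodes. An \emph{ordinary triple} is a set of three nodes whose pairs are
ordinary.

We take pairwise disjoint \emph{alphabets}: one, $C_{pq}=C_{qp}$, for each
pair that is not distant, and one, $E_p$, for each node. Each has two letters,
except for the special alphabet $C_*=C_{0,100}=\{c_0,\ldots,c_d\}$. Put
\[
B_p=\bigcup_q C_{pq},\qquad \Lambda_p=F(B_p)\times F(E_p).
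\]
The letters of $B_p\cup E_p$ are the letters \emph{at} $p$. An alphabet
$C_{pq}$ is \emph{outgoing} at $p$ if $\{p,q\}$ is, and \emph{inner} at $p$
otherwise. Each $C_{pq}$ is inner at one or both of its nodes.

A \emph{task} is a pair $(p,s)$, where $s$ belongs to $E_p$ or to an inner
alphabet at $p$. The circuit of the task is the $i$th circuit at $p$ if $s$ is
the $i$th letter of $E_p$ ($i=1,2$), and the $0$th circuit at $p$ otherwise.
Note that $s$ is not a letter at any of $p_1,\ldots,p_5$.

\subsection{The reflections}

Give each alphabet two symbols, called its \emph{families}. Two families are
\emph{opposite} if, for some $p$, one belongs to $E_p$ and the other to an
alphabet $C_{pq}$. There are at most $62750$ families. So we can reserve the
following distinct coordinates of $\Z^n$, leaving at least the first two
unused:
\begin{itemize}
\item a \emph{block} of three coordinates for each family;
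\item one coordinate for each ordered pair $(f,h)$ of distinct non-opposite
families, with basis vector $\be_{fh}$ and coordinate function $\be_{fh}^*$.
\end{itemize}
In the block of a family $f$, let $\xi_j=(1,j,j^2)$, and let $\eta_j$ be the
form with coefficients $8j^2-2$, $-16j$, $8$. Then
$\eta_i(\xi_j)=8(i-j)^2-2$. Define the \emph{reflection} $a=(f,j)\in\Gamma$ by
\[
va=v+\alpha_a(v)b_a,\qquad b_a=\xi_j+\sum_h\be_{fh},\qquad
\alpha_a=\eta_j+6\sum_h\be_{hf}^* .
\]
We have $\alpha_a(b_a)=-2$. If $c\neq a$, then $\alpha_c(b_a)=0$ when the
families of $a$ and $c$ are opposite, and $\alpha_c(b_a)\geq6$ otherwise.

The $j$th letter of an alphabet with families $f,f'$ is represented by the
matrix $(f,j)(f',j)$. Let $A_p$ be the set of reflections that occur in the
letters at $p$. Those from $B_p$ form the \emph{left side} of $A_p$, and those
from $E_p$ form the \emph{right side}. The two sides commute. Let $W_p$ be the
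abstract direct product of two free products of groups of order $2$, one on
each side. Then $\Lambda_p\leq W_p$, and $W_p$ maps to $\Gamma$.

Put $A_{pq}=A_p\cap A_q$. This set comes from $C_{pq}$, and is empty for a
distant pair. Observe that
\begin{equation}\label{six}
\alpha_c(b_a)=6\quad\text{for all }a\in A_p\setminus A_{pq}
\text{ and }c\in A_q\setminus A_{pq}.
\end{equation}

\subsection{Truncated reflections}

Fix $r=(f,j)$. Let $X$ be a set of families, none equal or opposite to $f$,
and put $\beta=\sum_{h\in X}\be_{fh}$ and $\chi=\sum_{h\in X}\be_{hf}^*$. With
$\xi=\xi_j$ and $\eta=\eta_j$ in the block of $f$, define $r_X$ and
$u_X=u_X(r)$ in $\Gamma$ by
\begin{align*}
v\,r_X&=v+\bigl(\eta(v)+6\chi(v)\bigr)(\xi+\beta),\\
v\,u_X&=v+3\chi(v)\xi+\bigl(3\chi(v)-\tfrac12\eta(v)\bigr)\beta,\\
v\,u_X^{-1}&=v-3\chi(v)\xi+\tfrac12\eta(v)\beta .
\end{align*}
Thus $r_X=r$ when $X$ is as large as possible. Both matrices are supported on
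the block of $f$ and the coordinates $\be_{fh},\be_{hf}$, $h\in X$. So they
fix $b_a$ and $\alpha_a$ when the family of $a$ is outside $X\cup\{f\}$. We
write $a\in X$ if the family of $a$ is in $X$.

\begin{lemma}\label{trunc}
Let $X$ and $Y$ be disjoint sets of families as above.
\begin{itemize}
\item[{\rm(i)}] $u_X^{-1}r_Yu_X=r_{X\cup Y}$.
\item[{\rm(ii)}] If neither $a$ nor $c$ has family $f$, then
$\alpha_c(b_ag)\geq\alpha_c(b_a)$ when $g$ is $u_X^{\pm1}$, $r_Y$, or
$(r_Yu_X)^{\pm1}$.
\item[{\rm(iii)}] If $a$ has family $f$ and $c$ does not, then
$\alpha_c(b_au_X^{-1})\geq\alpha_c(b_a)$ and
$\alpha_a(b_cu_X)\geq\alpha_a(b_c)$, except that both left-hand sides are zero
when $a=r$ and $c\in X$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $b_Y$ and $\alpha_Y$ be the vector and the form that define $r_Y$. The
formulae give $b_Yu_X=b_{X\cup Y}$ and
$\alpha_Y(vu_X^{-1})=\alpha_{X\cup Y}(v)$, which proves (i).

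In (ii), $\alpha_c(b_au_X^{-1})=\alpha_c(b_a)$, and $\alpha_c(b_au_X)$ exceeds
this by $0$ or $18$. Also $b_ar_Y-b_a$ is a non-negative multiple of $b_Y$, and
$\alpha_c(b_Y)\geq0$. The last two cases follow from $b_Yu_X=b_{X\cup Y}$ and
$(r_Yu_X)^{-1}=r_{X\cup Y}u_X^{-1}$.

In (iii), nothing changes unless $c\in X$. In that case the two quantities are
$6+3\alpha_r(b_a)$ and $6+3\alpha_a(b_r)$.
\end{proof}

\section{The gluing pattern}\label{4}

\subsection{Links}

An element of $\Gamma\times F$ with matrix $g$ is \emph{admissible} for
$(p,q)$ if $g$ fixes $b_c$ and $\alpha_c$ for all $c\in A_{pq}$, and
\[
\alpha_c(b_ag)>0,\quad \alpha_a(b_cg^{-1})>0\qquad
\text{for all }a\in A_p\setminus A_{pq},\ c\in A_q\setminus A_{pq}.
\]
A coordinate \emph{touches} $p$ if it is reserved for a family that occurs in
$A_p$, or for a pair containing such a family. Each coordinate touches at most
four nodes. An element of $\Gamma\times F$ touches the nodes touched by the
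coordinates on which its matrix is supported. It is \emph{small} if there are
at most $16$ such nodes. By \eqref{six}, an element that does not touch $q$ is
admissible for every $(p,q)$ and $(q,p)$.

Consider a task $(p_0,s)$, with $s=rr'$ as a product of reflections. Choose
distinct nodes $t,t'$ off its circuit, at which $s$ is not a letter, such that
$\{p_2,p_3,t\}$ and $\{p_3,p_4,t'\}$ are ordinary triples. Let $X$ and $X'$ be
the sets of families of the alphabets $C_{pq}$ within these two triples. They
are disjoint. Let $Y$ consist of all families outside $X$ that are not equal
or opposite to the family of $r$, and define $Y'$ from $X'$ and $r'$ in the
same way. Put
\[
u=u_X(r)\,u_{X'}(r'),\qquad \tilde r=r_Y,\qquad \tilde r'=r'_{Y'}.
\]
Each factor of $u$ has support disjoint from that of the other factor and of
the other reflection. So $u$ is small, Lemma~\ref{trunc} can be applied to its
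factors separately, and
\begin{equation}\label{conj}
u^{-1}\tilde r\,u=r,\qquad u^{-1}\tilde r'u=r'.
\end{equation}
Enumerate $Y$ as $h_1,h_2,\ldots$, and let $Y_k=\{h_1,\ldots,h_k\}$. The
\emph{chain} of $r$ consists of all the matrices $r_{Y_k}$ and
$(r_{Y_{k-1}}u_{\{h_k\}})^{\pm1}$. It starts with the small matrix
$r_\emptyset$ and ends with $\tilde r$. By Lemma~\ref{trunc}(ii), these
matrices and the $u_{\{h_k\}}^{\pm1}$ are admissible for all pairs in
$\{p_2,p_3,t\}$. The chain of $r'$ is defined likewise.

Let $\nu\colon F(C_*)\rightarrow F$ send $c_0$ to $1$ and $c_j$ to $x_j$. For
a letter $s$ at $p$, put $\nu_p(s)=\nu(s)$ if $p=100$ and $s\in C_*$, and
$\nu_p(s)=1$ otherwise. The \emph{label} of $s$ at $p$ is
$s\,\nu_p(s)\in\Gamma\times F$.

The group $\Gamma\times F$ is generated by the elementary matrices,
$\mathrm{diag}(-1,1,\ldots,1)$, and the $x_j$. The Steinberg presentation of
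$\SL(n,\Z)$ \cite[Corollary~10.3]{Milnor} gives a finite presentation on these
generators in which each relator involves at most four coordinates. Any small
element is a word in the generators all of whose initial segments are small:
use only its support and the first two coordinates. Choose such words for the
elements $u$, $u\,\nu_{p_0}(s)$, $r_\emptyset$, $r'_\emptyset$,
$u_{\{h\}}(r)$, $u_{\{h\}}(r')$ arising from the tasks. Let $\cals$ consist of
the generators, the initial segments of these words and of the relators, and
all their inverses. This is a finite set of small elements.

A \emph{link} is a triple $(p,q,g)$ of one of the following kinds. We regard
$(q,p,g^{-1})$ as the same link traversed backwards. Its alphabet is $C_{pq}$.
\begin{itemize}
\item[(L1)] The \emph{base links} $(p,q,1)$, for all pairs that are not
distant.
\item[(L2)] $(p,q,g)$, where $\{p,q\}$ is ordinary and $g\in\cals$ is
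admissible for $(p,q)$.
\item[(L3)] $(p,q,g)$, where $g$ is in a chain and $p,q$ are in the
corresponding triple.
\end{itemize}
There are finitely many links, and in each of them $g$ is admissible for
$(p,q)$.

\subsection{Cells}

A \emph{cell} is a set of links of one of the following kinds.
\begin{itemize}
\item[(C1)] The \emph{hub}, consisting of all base links.
\item[(C2)] A \emph{triangle} of links $(p,q,g)$, $(q,t,g')$, $(p,t,gg')$ on
an ordinary triple, not all of them base links.
\item[(C3)] The \emph{hexagon} of a task $(p_0,s)$, with links
\[
(p_0,p_1,1),\ (p_1,p_2,u^{-1}),\ (p_2,p_3,\tilde r),\ (p_3,p_4,\tilde r'),\
(p_4,p_5,u\,\nu_{p_0}(s)),\ (p_5,p_0,1).
\]
We call $p_0$ its \emph{home}.
\end{itemize}
The second and fifth triples in (C3) are links, by Lemma~\ref{trunc}(ii). By
\eqref{conj}, the product around a hexagon is the label of $s$ at $p_0$.

\begin{lemma}\label{once}
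Two different links at a node $p$ lie in at most one common cell, unless both
have alphabets outgoing at $p$.
\end{lemma}
\begin{proof}
A triangle is determined by any two of its links, and these are not both base
links. The two links of a hexagon at $p_k$, $k\geq1$, lead to a distant pair,
so they do not lie in a triangle. At least one of them is on an ordinary pair
and is not a base link. Its pair determines the home, and its matrix
determines the letter.
\end{proof}

\begin{proposition}\label{solve}
Let $\theta$ assign an element of a group $T$ to each directed link, with
inverse elements for opposite directions. Suppose that $\theta$ is trivial on
base links and that $\theta(p,q,g)\theta(q,t,g')=\theta(p,t,gg')$ for each
triangle. Then there is a homomorphism
$\Sigma\colon\Gamma\times F\rightarrow T$ with $\theta(p,q,g)=\Sigma(g)$ for
every link.
\end{proposition}
\begin{proof}
Let $(p,q,g)$ and $(p',q',g)$ be links of kind (L2). Since
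$16+4\cdot48<250$, some node $t$ not touched by $g$ forms ordinary pairs with
$p,q,p',q'$. Similarly, some node $t'$ not touched by $g$ forms ordinary pairs
with $p,p',t$. Two triangles give
$\theta(p,q,g)=\theta(p,t,g)=\theta(t',t,g)$, and the same holds for $p',q'$.
So we have a well-defined $\theta(g)$ for $g\in\cals$.

If $g,g',gg'\in\cals$, then some ordinary triple is touched by none of them.
Hence $\theta(g)\theta(g')=\theta(gg')$. By the choice of $\cals$, the values
of $\theta$ on the generators define a homomorphism $\Sigma$ that agrees with
$\theta$ on $\cals$.

It remains to treat a chain. Suppose that the claim holds for $r_{Y_{k-1}}$ on
all pairs in the triple; this is so for $k=1$. Triangles on the triple give
the claim first for $r_{Y_{k-1}}u_{\{h_k\}}$, and then for
$r_{Y_k}=u_{\{h_k\}}^{-1}\cdot r_{Y_{k-1}}u_{\{h_k\}}$.
\end{proof}

\section{The main construction}\label{5}

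Fix an even integer $R\geq4$, to be specified in Section~\ref{6}. Nothing in
Sections~\ref{3} and~\ref{4} depends on $R$. A word is \emph{short} if its
length is at most $R$. Overlining denotes the image of a word in the groups
defined next.

\subsection{Groups for the alphabets}

For $C=C_{pq}$, let $\Phi_C$ be free on symbols $k_{e,\tau}$. Here $e$ is a
link with alphabet $C$, and $\tau$ is a cell other than the hub that contains
$e$. For the hub $\tau$ we put $k_{e,\tau}=1$. We construct a group
$Q_C\geq\Phi_C$ and a surjection $F(C)\rightarrow Q_C$ such that
\begin{equation}\label{deep}
\bar w\notin\Phi_C\quad\text{whenever }w\in F(C)\text{ and }1\leq|w|\leq R+1.
\end{equation}
If $C\neq C_*$, place the two letters of $C$, as elements of infinite order,
in the first two factors of $U*U*U$. Place $\Phi_C$ in the third factor, and
apply Lemma~\ref{quotient}. Then $Q_C$ is invisible.

The special alphabet has $\Phi_{C_*}=1$. Let $Q_{C_*}=L*\langle c_0\rangle$,
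and put
\[
\bar c_0=c_0,\qquad \bar c_j=c_0^{a_j}x_jc_0^{2a_j},\qquad a_j=4^j(R+2).
\]
In a reduced word of length at most $R+1$, the power of $c_0$ between two
successive syllables from $L$ is non-trivial. So \eqref{deep} holds. The map
$\nu$ induces the retraction $Q_{C_*}\rightarrow L$, which we also call $\nu$.
Substituting $c_0^{-a_j}c_jc_0^{-2a_j}$ for $x_j$ in relators, we see that
\begin{equation}\label{relators}
\nu\bigl(\ker(F(C_*)\rightarrow Q_{C_*})\bigr)=\ker(F\rightarrow L).
\end{equation}

\subsection{Groups for the nodes}

Fix a node $p$. Take a symbol $z_e$ for each link $e$ at $p$ that is not a base
link, and put $z_e=1$ for base links. Take a symbol $y_\tau$ for each triangle
or hexagon $\tau$ through $p$. We amalgamate in two stages.

Let $G_0$ be free on the $z_e$ and on those $y_\tau$ for which $\tau$ is not a
hexagon with home $p$. For an inner alphabet $C$, map $\Phi_C$ to $G_0$ by
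$k_{e,\tau}\mapsto z_e^{-1}y_\tau$. This is injective, since a cell has at
most one link with alphabet $C$. Let $\Zin$ be obtained from $G_0$ by
amalgamating $Q_C$ along $\Phi_C$ for each inner $C$.

Let $G_1$ be free on the remaining $y_\tau$, and put
$\Zin^+=\Zin*F(E_p)*G_1$. Let $\tau$ be the hexagon of the task $(p,s)$, with
first link $e$ and last link $e'$. We map
\[
k_{e,\tau}\mapsto y_\tau,\qquad
k_{e',\tau}\mapsto
\begin{cases} y_\tau\bar s& \text{if } s\in B_p,\\
\bar s^{-1}y_\tau& \text{if } s\in E_p.\end{cases}
\]
This defines maps $\Phi_C\rightarrow\Zin^+$ for the six outgoing alphabets.
They are injective, and remain so after composition with the retraction
$\rho\colon\Zin^+\rightarrow G_1$. Let $Z$ be obtained from $\Zin^+$ by
amalgamating these six $Q_C$ along their $\Phi_C$.

Sorting the outgoing alphabets by their circuits gives $Z=Z_0*Z_1*Z_2$. Here
$\Zin\leq Z_0$, and for $i=1,2$ the factor $Z_i$ contains the $i$th letter of
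$E_p$ and the two outgoing $Q_C$ of the $i$th circuit. Each $Z_i$ is finitely
generated and recursively presented, so embeds in $U$. Apply
Lemma~\ref{quotient} with $k=R+4$ to the two letters of $E_p$, and to two
letters of $B_p$ lying in $Z_1$ and $Z_2$. We obtain an invisible group $Q_p$
and a map $Z\rightarrow Q_p$ that is injective on each $Z_i$. Both $F(B_p)$
and $F(E_p)$ map onto $Q_p$.

The group $\Lambda_p$ acts transitively on the set $Q_p$ by
\[
y\cdot(w_1,w_2)=\bar w_2^{-1}\,y\,\bar w_1 .
\]
The stabilizer $P_p$ of $1$ is a fibre product as in Lemma~\ref{fibre}. The
\emph{port} of a link $e$ at $p$ with alphabet $C$ is the coset
$z_eQ_C\subseteq Q_p$. The \emph{points} of a cell $\tau$ in $Q_p$ are the
elements $z_ek_{e,\tau}$, where $e\in\tau$ is a link at $p$. The hub has the
single point $1$. The hexagon of a task $(p,s)$ has the two points $y_\tau$
and $y_\tau\cdot s$. Any other cell through $p$ has the single point $y_\tau$.

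\begin{lemma}\label{separate}
Let $e,e'$ be links at $p$ with alphabets $C,C'$.
\begin{itemize}
\item[{\rm(i)}] If a short word of $F(C)$ carries $z_ek_{e,\tau}$ to
$z_ek_{e,\tau'}$, then the word is trivial and $\tau=\tau'$.
\item[{\rm(ii)}] Let $w\in\Lambda_p$ be short, and shortest in $F(C)wF(C')$.
Suppose that $y$ is in the port of $e$ and $y\cdot w$ is in the port of $e'$.
Then either $e=e'$ and $w=1$, or there is a cell $\tau$ containing $e$ and
$e'$ with $y=z_ek_{e,\tau}$ and $y\cdot w=z_{e'}k_{e',\tau}$. In the second
case, $w=s^{\pm1}$ if $\tau$ is the hexagon of a task $(p,s)$, and $w=1$
otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{deep}. For (ii), write $w=(w_1,w_2)$. There are
$k\in Q_C$ and $k'\in Q_{C'}$ with $y=z_ek$ and
\begin{equation}\label{eq}
z_e\,k\,\bar w_1\,k'\,z_{e'}^{-1}=\bar w_2 .
\end{equation}
This relation has syllable length at most $R+4$, so it holds in $Z$. The word
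$w_1$ does not begin with a letter of $C^{\pm1}$ or end with a letter of
$C'^{\pm1}$. By \eqref{deep}, each maximal subword of $w_1$ in one alphabet $D$
has image in $Q_D\setminus\Phi_D$.

\emph{Cosets in $G_0$.} For an inner alphabet $C$, form a graph with a vertex
$o_e$ for each link $e$ of $C$. Write $*$ for the vertex of the base link.
Draw an edge from $o_e$ to $*$ labelled $y_\tau$ for each triangle or hexagon
$\tau\ni e$, and one labelled $z_e$ if $o_e\neq *$. No label is repeated, and
$z_e\Phi_C$ is the set of labels of reduced paths from $o_e$ to $*$. So
different links of $C$ give different cosets.

Now let $C'\neq C$ be inner. An element of $z_e\Phi_C\cap z_{e'}\Phi_{C'}$
labels a reduced path from $(o_e,o_{e'})$ to $(*,*)$ in the product graph,
whose edges are the pairs of edges with equal labels. By Lemma~\ref{once},
this graph consists of isolated vertices and a star with centre $(*,*)$. Hence
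the element is $1$ and both links are base links, or it is $y_\tau$ for a cell
$\tau$ containing both links.

\emph{Equations in $\Zin$.} By the normal form theorem for amalgams, a
non-trivial word of length at most $R+1$ in the inner alphabets is non-trivial
in $\Zin$. Suppose that $e,e'$ are inner, $w_1$ is a word in the inner
alphabets, and $w_2=1$. The same theorem applied to \eqref{eq} gives $w_1=1$.
It also gives $kk'\in\Phi_C$ if $C=C'$, and $k\in\Phi_C$, $k'\in\Phi_{C'}$ if
$C\neq C'$. The conclusion then follows from the description of cosets.
Similarly, suppose that one or both of the links are outgoing, and that the
corresponding elements $k,k'$ are trivial. Then $w_1=1$, $y=1$, and both links
are base links.

\emph{The general case.} First let $w_1=1$ and $C=C'$. If $C$ is inner, then
$w_2=1$ and we are done. If $C$ is outgoing, then $e=e'$ and
$kk'=\bar w_2\in Q_C\cap\Zin^+=\Phi_C$. Applying $\rho$ gives $w_2=1$.

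Otherwise, consider the syllables of \eqref{eq} that lie in
$Q_D\setminus\Phi_D$ for an outgoing alphabet $D$. Two successive ones with
the same $D$ are separated by a non-trivial element of $\Zin$. This is not in
$\Phi_D$, because $\rho$ kills it. By the normal form theorem there are no
such syllables. So $w_1$ is a word in the inner alphabets, and \eqref{eq} is
an equation in the free product $\Zin^+$. We have $\rho(k)\rho(k')=1$. If
$\rho(k)=1$, then $w_2=1$ and we are in a case already treated.

Suppose that $\rho(k)\neq1$. Then $C$ and $C'$ are outgoing alphabets of the
same circuit. If $C=C'$, then $k'=k^{-1}$, and \eqref{eq} makes $\bar w_1$
conjugate into another free factor. This forces $w_1=1$, which was excluded.
So, reversing the path if necessary, $C=C_{p_0p_1}$ and $C'=C_{p_0p_5}$. Write
$k=\omega(y_\tau)$ as a reduced word in the $y_\tau$, and let $s_\tau$ be the
letter of $\tau$.

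For the $0$th circuit, \eqref{eq} reads
$\bar w_2^{-1}\omega(y_\tau)\bar w_1=\omega(y_\tau\bar s_\tau)$. Compare
normal forms. The word $\omega$ cannot begin with some $y_\tau^{-1}$, since
the right side would then begin with a non-trivial element of $\Zin$. Nor can
it have a second letter, since $\bar s_\tau$ or
$\bar s_\tau\bar s_{\tau'}^{-1}\neq1$ would stand between the first two. So
$\omega=y_\tau$ and $w=s_\tau$. Each of the other circuits has only one
hexagon $\tau$, and \eqref{eq} reads
$\bar w_2^{-1}y_\tau^{\,j}\,\bar w_1=(\bar s_\tau^{-1}y_\tau)^j$. This forces
$j=1$ and $w=s_\tau$.
\end{proof}

\subsection{The group and its finite quotients}

We define a connected graph $\Omega$ whose vertex set is the disjoint union of
the $Q_p$. Its edges have labels in $\Gamma\times L$, which are inverted when
an edge is reversed. There are two kinds of edge.
\begin{itemize}
\item A \emph{step} goes from $y\in Q_p$ to $y\cdot s$, where $s$ is a letter
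at $p$. It carries the label of $s$ at $p$.
\item For a link $e=(p,q,g)$ with alphabet $C$, and $k\in Q_C$, an
\emph{arrow} goes from $z_ek\in Q_p$ to $z_ek\in Q_q$. (Here $z_e$ is the
symbol of the relevant node.) Its label is $g$, except that for the special
link $(0,100,1)$ it is $\nu(k)\in L$.
\end{itemize}
Steps \emph{slide} across arrows. That is, for $s\in C$, the step $s$ followed
by an arrow of $e$ has the same ends and label as an arrow of $e$ followed by
the step $s$. For the special link this is the identity
$s\cdot\nu(k\bar s)=\nu(k)\cdot s\,\nu(s)$. For the others it follows from
admissibility.

We identify a cell $\tau$ with the subgraph formed by the arrows with
$k=k_{e,\tau}$, $e\in\tau$, together with the step from $y_\tau$ to
$y_\tau\cdot s$ in the case of a hexagon. Every loop in a cell has trivial
label.

Let $o=1\in Q_0$, and let $\widetilde H\leq\Gamma\times L$ be the group of
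labels of loops at $o$. By sliding, $\widetilde H$ is generated by conjugates
of the images of the $P_p$, and one further element for each link. So it is
finitely generated by Lemma~\ref{fibre}.

\begin{proposition}\label{completion}
The inclusion $\widetilde H\leq\Gamma\times L$ induces an isomorphism of
profinite completions.
\end{proposition}
\begin{proof}
For each vertex $y$, let $g_y$ be the label of a path from $o$ to $y$, with
$g_o=1$.

Let $K\geq\widetilde H$ have finite index in $\Gamma\times L$. The map
$y\mapsto Kg_y$ is $\Lambda_p$-equivariant on $Q_p$ and has finite image. By
Lemma~\ref{fibre} it is constant on $Q_p$, and because of the hub it is
constant on $\Omega$. So $K$ contains the labels of all arrows. These generate
$\Gamma\times L$. Thus the map of completions is surjective.

For injectivity, we extend a homomorphism $\pi$ from $\widetilde H$ to a
finite group $T$. Give a path from $y$ to $y'$ with label $g$ the \emph{value}
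$\pi(g_y\,g\,g_{y'}^{-1})$. Values are multiplicative, depend only on ends and
labels, and agree with $\pi$ on loops at $o$. These properties persist if the
value is replaced by $\zeta(y)\cdot\mathrm{value}\cdot\zeta(y')^{-1}$, for any
function $\zeta$ from vertices to $T$ with $\zeta(o)=1$. We first use this
freedom to give all paths in the hub the value $1$.

The values of loops of steps at $1\in Q_p$ define a homomorphism on $P_p$. By
Lemma~\ref{fibre} it extends to $\sigma_p\colon\Lambda_p\rightarrow T$. Define
$\zeta(1\cdot w)$ to be $\sigma_p(w)^{-1}$ times the value of the path $w$
from $1$. This is well defined and trivial on the hub. After this second
change, every step $s$ in $Q_p$ has value $\sigma_p(s)$.

Let $e=(p,q,g)$ have alphabet $C$, and let $\theta_e(k)$ be the value of its
arrow at $k\in Q_C$. Sliding gives
\begin{equation}\label{slide}
\theta_e(k\bar w)=\sigma_p(w)^{-1}\theta_e(k)\,\sigma_q(w),\qquad w\in F(C).
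\end{equation}
So $\theta_e$ is an $F(C)$-equivariant map from $Q_C$ to a finite set. If
$C\neq C_*$, then $Q_C$ is invisible and $\theta_e$ is constant. Therefore the
elements $\theta_e(1)$ satisfy the hypotheses of Proposition~\ref{solve}. Let
$\Sigma\colon\Gamma\times F\rightarrow T$ be the resulting homomorphism.

The hexagon of a task $(p,s)$ shows that $\sigma_p(s)=\Sigma(s\,\nu_p(s))$. A
letter of an alphabet $C_{pq}$ that is outgoing at $p$ has a task at $q$, and
\eqref{slide} for the base link gives $\sigma_p(s)=\sigma_q(s)$. So this
formula holds for every letter at every node.

Finally, let $e$ be the special link. Since $\theta_e(1)=1$, \eqref{slide}
gives
\[
\theta_e(\bar w)=\Sigma(w)^{-1}\Sigma(w\,\nu(w))=\Sigma(\nu(w)),
\qquad w\in F(C_*).
\]
Take $\bar w=1$. By \eqref{relators}, $\Sigma$ factors through
$\Gamma\times L$. Now every edge of $\Omega$ has value equal to $\Sigma$ of
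its label, so $\Sigma$ extends $\pi$.
\end{proof}

\section{Faithfulness and thinness}\label{6}

We now show that, for large $R$, the projection
$\widetilde H\rightarrow\Gamma$ is injective and not surjective.

\subsection{A normal form}

A \emph{jump} is an arrow, or a path within one cell between points over a
distant pair of nodes. The alphabet of a jump is that of its link in the first
case, and is empty in the second. Any path within a cell has the same ends and
label as a path made of steps and at most one jump.

Represent an element of $\widetilde H$ by a loop
\begin{equation}\label{loop}
w_0\,J_1\,w_1\cdots J_m\,w_m
\end{equation}
at $o$, with $m$ as small as possible. Here $J_i$ is a jump with alphabet
$C_i$, and $w_i$ is a path of steps, regarded as an element of some
$\Lambda_p$. Note that $m\neq1$.

\begin{lemma}\label{long}
For $0<i<m$, the double coset $F(C_i)w_iF(C_{i+1})$ contains no short word.
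\end{lemma}
\begin{proof}
Suppose otherwise. By sliding, we may assume that $w_i$ is short, and shortest
in its double coset. If $J_i$ is an arrow, let $e$ be its link. If not, let
$e$ be a link of its cell through the end of $J_i$. Choose $e'$ similarly for
$J_{i+1}$, and let $C,C'$ be the alphabets of $e,e'$. Write $w_i=cwc'$ without
cancellation, where $c\in F(C)$, $c'\in F(C')$, and $w$ is shortest in
$F(C)w_iF(C')$. We can take $c=1$ if $J_i$ is an arrow, and $c'=1$ if
$J_{i+1}$ is an arrow. Apply Lemma~\ref{separate}(ii) to $w$.

Suppose that $e=e'$ and $w=1$. If either jump is an arrow, then $w_i=1$ by
minimality. If neither is, then $w_i=1$ and the two cells coincide, by
Lemma~\ref{separate}(i). So the two jumps cancel, or lie in one cell.

In the other case, $w$ lies in a cell $\tau$ containing $e$ and $e'$. By
Lemma~\ref{separate}(i), $c=c'=1$ and both jumps lie in $\tau$.

Either way, $J_iw_iJ_{i+1}$ can be replaced by a path with at most one jump.
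This contradicts the choice of $m$.
\end{proof}

\begin{lemma}\label{cross}
The matrix of a jump from $Q_p$ to $Q_q$ has the form $wgw'$, where $w\in W_p$
and $w'\in W_q$ have length at most $2$, and are trivial if the jump is an
arrow. The matrix $g$ lies in a finite set independent of $R$, and fixes $b_c$
and $\alpha_c$ for $c\in A_{pq}$. The integers
\[
\alpha_c(b_ag),\qquad a\in A_p\setminus A_{pq},\quad c\in A_q\setminus A_{pq},
\]
are non-negative, and are positive if $A_{pq}\neq\emptyset$. Moreover, either
each $a$ is involved in at most one zero, or each $c$ is.
\end{lemma}
\begin{proof}
For arrows this is admissibility, and for the hub it is \eqref{six}. Consider
the hexagon of $(p_0,s)$, where $s=rr'$. By \eqref{conj}, the paths in it from
$y_\tau\in Q_{p_0}$ to the points over $p_1,\ldots,p_5$ have matrices
\[
1,\quad u^{-1},\quad ru^{-1},\quad rr'u^{-1},\quad rr'.
\]
So a jump from $p_0$ to a distant node has matrix $wu^{-1}$, where
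$w\in\langle r,r'\rangle$ has length at most $2$. Take $g=u^{-1}$. By
Lemma~\ref{trunc}, the only zeros are at $a=r$, $c\in X$ and at $a=r'$,
$c\in X'$. Since $X\cap X'=\emptyset$, each $c$ is involved in at most one.
For the reverse jump take $g=u$; then each $a$ is involved in at most one.

Any other jump in the hexagon has matrix $g=u^{i}wu^{-j}$, with $w$ as before
and $i,j\in\{0,1\}$. The families of $r$ and $r'$ do not occur at either end.
By Lemma~\ref{trunc}, $\alpha_r$ and $\alpha_{r'}$ are non-negative on
$b_au^i$. Hence $b_au^iw=b_au^i+\lambda b_r+\lambda'b_{r'}$ with
$\lambda,\lambda'\geq0$. The form $v\mapsto\alpha_c(vu^{-j})$ is non-negative
on $b_r$ and $b_{r'}$, and is at least $6$ on $b_au^i$. So there are no zeros.
\end{proof}

\subsection{An invariant cone}

Let $a_1\cdots a_l$ be a reduced word in one side of $A_p$, and let
$v\in\R^n$. The \emph{increments} are
$\lambda_j=\alpha_{a_j}(va_1\cdots a_{j-1})$, so that
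$va_1\cdots a_l=v+\sum_j\lambda_jb_{a_j}$. They are unaffected by reflections
from the other side.

\begin{lemma}\label{grow}
If $\lambda_1\geq0$, and $\alpha_a(v)\geq-\lambda_1$ for all $a$ in this side,
then $\lambda_{j+1}\geq3\lambda_j$ for all $j$.
\end{lemma}
\begin{proof}
By induction,
$\lambda_{j+1}\geq-\lambda_1+6\lambda_j-2(\lambda_1+\cdots+\lambda_{j-1})
\geq4\lambda_j$.
\end{proof}

Let $v_0$ be the sum of the $b_a$, and $\phi$ the sum of the $\alpha_a$, over
the four reflections on the right side of $A_0$. Then $\phi(v_0)>0$, and
$\phi(b_a)\geq0$ for all $a\in A_0$.

\begin{proposition}\label{cone}
Let $R$ be large enough, and let $h$ be the matrix of the loop \eqref{loop}.
Then $\phi(v_0h)>0$. If $m>0$, then $\phi(v_0h)>\phi(v_0)$.
\end{proposition}
\begin{proof}
Let $\kappa$ be the largest $\alpha_c(b_a)$, and put $\delta=1/(\kappa+2)$.
Fix a norm on $\R^n$. Choose $M\geq1$ such that $\|b_a\|,\|b_ag\|\leq M$ and
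$\|zg\|,|\alpha_a(z)|,|\alpha_a(zg)|\leq M\|z\|$, for all vectors $z$,
reflections $a$, and matrices $g$ from Lemma~\ref{cross}. Put
$\varepsilon=\delta/(4\kappa M)$. None of these constants depends on $R$.
Choose $R$ so that $\Theta=3^{R/2-4}\delta/2$ satisfies
\[
\Theta\geq 3M/\varepsilon,\qquad \delta\Theta>\phi(v_0).
\]

Absorb the words $w,w'$ of Lemma~\ref{cross} into their neighbours. We get
$h=w_0g_1w_1\cdots g_mw_m$, where now each $w_i$ is in some $W_p$. Let $D_i$
be the set $A_{pq}$ of the $i$th jump. By Lemma~\ref{long}, for $0<i<m$ every
element of $\langle D_i\rangle w_i\langle D_{i+1}\rangle$ has length at least
$2R-4\geq R$. Since $g_i$ commutes with $D_i$, we can arrange, working from
$i=m$ down to $i=1$, that the left component of $w_i$ does not begin with an
element of $D_i$. For $0<i<m$, delete the longest final segment of this
component that lies in $\langle D_{i+1}\rangle$. Either what remains, or the
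right component, has length at least $R/2$. Call such a word the \emph{long
part} of $w_i$. Its last letter is not in $D_{i+1}$.

We claim that for $1\leq i\leq m$, the vector $v=v_0w_0g_1\cdots w_{i-1}$ has
an expression $v=\sum_{a\in A_p}\mu_ab_a+z$. Here $p$ is the node of
$w_{i-1}$, all $\mu_a\geq0$, and, with $\mu=\sum_{a\notin D_i}\mu_a$,
\begin{equation}\label{state}
\mu\geq\Theta^{i-1},\qquad \|z\|\leq\varepsilon\mu,\qquad
\mu_a\leq(\kappa+1)\sum_{a'\neq a}\mu_{a'}\quad\text{for all }a.
\end{equation}
The last inequality will come from the following observation. Applying the
reflection $a$ to such an expression, with $z$ kept fixed, changes only
$\mu_a$, and the new coefficient is at most
\begin{equation}\label{balance}
\kappa\sum_{a'\neq a}\mu_{a'}+\alpha_a(z).
\end{equation}

The left side of $A_0$ fixes $v_0$, and $\alpha_a(v_0)>0$ on the right side.
So the increments of $w_0$ are non-negative, by Lemma~\ref{grow}. This settles
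the case $m=0$ of the proposition. With \eqref{balance}, it also proves the
claim for $i=1$, where $z=0$.

Assume the claim for $i$. Let $q$ be the node of $w_i$, and put $D=D_i$,
$v^\circ=\sum_{a\notin D}\mu_ab_a$, and
\[
x=vg_i=\sum_{a\in D}\mu_ab_a+z',\qquad z'=(v^\circ+z)g_i.
\]
For $c\in A_q\setminus D$ we have $\alpha_c(v^\circ g_i)\geq0$. In fact
$\alpha_c(v^\circ g_i)\geq\delta\mu$, apart from at most one
\emph{exceptional} $c$, which can exist only if $D=\emptyset$. To see this,
use Lemma~\ref{cross}. If there are no zeros, it is clear. If each $c$ is
involved in at most one zero, it follows from the last inequality of
\eqref{state}. If each $a$ is involved in at most one zero, then the values
for any two different $c$ add up to at least $\mu$.

The term $z$ contributes at most $\delta\mu/(4\kappa)$ in absolute value to
each $\alpha_c(x)$. Suppose that a component of $w_i$ begins with the
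exceptional $c$, and that $\alpha_c(x)<0$. Then we delete this letter, replace
$x$ by $xc$, and put the difference into $z'$. This makes $\alpha_c(x)$
positive and lowers the other forms by at most $\delta\mu/4$. In all cases we
now have $\|z'\|\leq3M\mu$, and:
\begin{itemize}
\item $\alpha_c(x)\geq\delta\mu/2$ for non-exceptional $c\in A_q\setminus D$,
with an extra $6\sum_{a\in D}\mu_a$ if $c$ is on the left side;
\item $\alpha_c(x)\geq-\delta\mu/(4\kappa)$ for exceptional $c$, and
$\alpha_c(x)\geq0$ if it begins a component;
\item $\alpha_c(x)=\alpha_c(v)\geq-2\mu_c-\delta\mu/(4\kappa)$ for $c\in D$.
\end{itemize}
So Lemma~\ref{grow} applies to both components of $w_i$. All increments are
non-negative, and the second increment of a component is at least
$\delta\mu/2$.

Let $i<m$. We express $xw_i$ with remainder $z'$, and with coefficients
$\mu'_a$ obtained by adding the increments to the $\mu_a$, $a\in D$. The last
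two increments of the long part are at least $\Theta\mu$. They belong to
different reflections, and the last is not in $D_{i+1}$. This gives the first
two inequalities of \eqref{state} for $i+1$. It also gives
$\sum_{a'\neq a}\mu'_{a'}\geq\Theta\mu\geq M\|z'\|$ for every $a$. If $a$
occurs in $w_i$, the third inequality follows from \eqref{balance} at its last
occurrence. If $a$ does not occur, then $\mu_a'=0$, or $a\in D$ and
\[
\mu'_a=\mu_a\leq(\kappa+1)\Bigl(\mu+\sum_{a'\in D\setminus\{a\}}\mu_{a'}\Bigr)
\leq(\kappa+1)\sum_{a'\neq a}\mu'_{a'}.
\]
The claim is proved.

For $i=m$ we have $q=0$. At least three of the four summands of $\phi(x)$ are
at least $\delta\mu/2$, so $\phi(x)\geq\delta\mu$. The increments of $w_m$ do
not decrease $\phi$. Since $m\geq2$, we conclude that
$\phi(v_0h)\geq\delta\Theta>\phi(v_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $R$ as in Proposition~\ref{cone}. If an element of $\widetilde H$ has
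matrix $1$, then $m=0$ in \eqref{loop}. Steps in $Q_0$ have trivial
$L$-component, so the element is trivial. Thus $\widetilde H$ is the graph of
a homomorphism $\psi\colon H_0\rightarrow L$, for some $H_0\leq\Gamma$.

By Proposition~\ref{completion}, $H_0$ is dense in $\widehat\Gamma$. By
Proposition~\ref{cone}, $-1\notin H_0$. Hence $H_0$ has infinite index in
$\Gamma$. Put $H=H_0\cap\Delta$. This has finite index in $H_0$, so is
finitely generated. The isomorphism
$\widehat{H_0}\cong\widehat\Gamma\times\widehat L$ restricts to an isomorphism
of open subgroups $\widehat H\cong\widehat\Delta\times\widehat L$. In
particular $H$ surjects modulo almost all primes, so it is Zariski dense (see
\cite[Section~3.2]{DFH}). Finally, $\widehat\Delta$ embeds in
$\SL(n,\widehat\Z)$ by \cite{BMS}, so $C(H)\cong\widehat L$.
\end{proof}

\section{Applications}\label{7}

In this section $n\geq10^{10}$ and $\Delta=\SL(n,\Z)$. So the group $H$ of
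Theorem~\ref{main} surjects modulo every positive integer, whatever $L$ is.

\subsection{Alternating quotients}

\begin{corollary}\label{alt}
Let $S$ be a set of odd integers greater than $3$. The following are
equivalent.
\begin{itemize}
\item[{\rm(i)}] There is a finitely generated Zariski dense $H\leq\SL(n,\Z)$
such that, for $k\geq5$, $\Alt(k)$ is a quotient of $H$ if and only if
$k\in S$.
\item[{\rm(ii)}] The complement of $S$ is recursively enumerable.
\end{itemize}
In {\rm(i)} we may take $H$ to be thin and to surject modulo every integer.
\end{corollary}
\begin{proof}
Assume (i), and fix generators of $H$. We can list the words that are trivial
in $H$. The group $\Alt(k)$ fails to be a quotient exactly when each of the
finitely many generating tuples of $\Alt(k)$ of the right length violates a
word on the list. This gives (ii).

For the converse we use a group of B.~H.~Neumann \cite{Neumann}. Let
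$N\leq\prod_k\Alt(k)$, with $k\geq5$ odd, be generated by the two elements
that act on each $\Z/k\Z$ as $(0\ 1\ 2)$ and as $j\mapsto j+1$. Then $N$
contains $\bigoplus_k\Alt(k)$. The quotient is an extension of the infinite
simple group of finitary even permutations of $\Z$ by $\Z$. Whether a word of
length $l$ is trivial in $\Alt(k)$ is independent of $k$ once $k>2l+3$. So we
can decide whether a word is trivial in $N$, and whether it lies in a given
factor $\Alt(k)$. By (ii), $L=N/\bigoplus_{k\notin S}\Alt(k)$ is recursively
presented.

A non-abelian finite simple quotient of $L$ cannot kill every factor
$\Alt(k)$, and so it is the image of one of them. Hence these quotients are
the $\Alt(k)$ with $k\in S$. The simple quotients of $\SL(n,\Z)$ are groups
$\mathrm{PSL}(n,\ell)$, which are not alternating. Now apply
Theorem~\ref{main}.
\end{proof}

Choosing $S$ non-recursive, we obtain the answer to
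\cite[Problem~6]{DongRauzy}.

\begin{corollary}\label{noalg}
There is a finitely generated Zariski dense $H\leq\SL(n,\Z)$, surjecting
modulo every integer, such that no algorithm decides, given $k$, whether
$\Alt(k)$ is a quotient of $H$.
\end{corollary}

\subsection{Subgroup growth}

Let $s_m(G)$ be the number of subgroups of index at most $m$ in $G$.

\begin{corollary}\label{growth}
There is a constant $c=c(n)$ with the following property. For every finitely
generated recursively presented group $L$, some finitely generated thin
$H\leq\SL(n,\Z)$ satisfies
\[
s_m(L)\leq s_m(H)\leq m^{c\log m}s_m(L)\qquad\text{for all }m.
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{main} we may count subgroups of $\Delta\times L$, and the
lower bound is clear. A subgroup of index at most $m$ is determined by its
projection $V_1$ to $\Delta$, its intersection $V_2$ with $L$, and a
homomorphism $V_1\rightarrow N_L(V_2)/V_2$. The kernel of this homomorphism
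has index at most $m$ in $\Delta$. The target has order at most $m$, and the
image has a generating set of size at most $\log_2m$. So there are at most
$s_m(\Delta)^2s_m(L)\,m^{\log_2m}$ subgroups. Since $\Delta$ has subgroup
growth type $m^{\log m/\log\log m}$ \cite[Chapter~6]{LubotzkySegal}, the
result follows.
\end{proof}

For example, Segal and Shalev \cite{SegalShalev} constructed finitely
presented groups of subgroup growth type $2^{m^{1/k}}$ for every integer
$k\geq2$. Each of these types is therefore attained by a thin subgroup of
$\SL(n,\Z)$.

\subsection{Linearity}

Let $L$ be the Grigorchuk group \cite{Grigorchuk}. It is a finitely generated,
residually finite, infinite torsion group with solvable word problem. So
$\SL(n,\Z)\times L$ is residually finite, and is not linear over any field.
By Theorem~\ref{main} it has a finitely generated subgroup with the same
profinite completion that is linear over $\Z$.

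\begin{remark}
The bound on $n$ in Theorem~\ref{main} has not been optimized. The theorem is
false for $n=2$, since $\SL(2,\Z)$ is virtually free. Our method needs
products of non-abelian free groups, and says nothing about $n=3$. We also do
not claim that every congruence kernel of a dense group has the form
$\widehat L$, or that $H$ is finitely presented. The group in
Corollary~\ref{noalg} cannot be finitely presented.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Nonarithmetic superrigid groups:
counterexamples to Platonov's conjecture}, Ann. of Math. (2) \textbf{151}
(2000), 1151--1173.

\bibitem{BMS} H.~Bass, J.~Milnor, and J.-P.~Serre, \emph{Solution of the
congruence subgroup problem for $\mathrm{SL}_n$ $(n\geq3)$ and
$\mathrm{Sp}_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967),
59--137.

\bibitem{Bridson} M.~R.~Bridson, \emph{The homology of groups, profinite
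completions, and echoes of Gilbert Baumslag}, arXiv:1907.08072.

\bibitem{BG} M.~R.~Bridson and F.~J.~Grunewald, \emph{Grothendieck's problems
concerning profinite completions and representations of groups}, Ann. of
Math. (2) \textbf{160} (2004), 359--373.

\bibitem{DGK} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel, \emph{Combination
theorems in convex projective geometry}, arXiv:2407.09439.

\bibitem{DFH} A.~S.~Detinko, D.~L.~Flannery, and A.~Hulpke, \emph{The strong
approximation theorem and computing with linear groups}, J. Algebra
\textbf{529} (2019), 536--549.

\bibitem{DongRauzy} R.~Dong and E.~Rauzy, \emph{Torsion-freeness problem for
matrix groups}, arXiv:2609.15378.

\bibitem{Grigorchuk} R.~I.~Grigorchuk, \emph{On Burnside's problem on periodic
groups}, Funktsional. Anal. i Prilozhen. \textbf{14} (1980), 53--54.

\bibitem{Higman} G.~Higman, \emph{Subgroups of finitely presented groups},
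Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem{LubotzkySegal} A.~Lubotzky and D.~Segal, \emph{Subgroup growth},
Birkh\"auser, Basel, 2003.

\bibitem{LyndonSchupp} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial
group theory}, Springer, Berlin, 1977.

\bibitem{Mihailova} K.~A.~Mihailova, \emph{The occurrence problem for direct
products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{Milnor} J.~Milnor, \emph{Introduction to algebraic $K$-theory},
Princeton University Press, Princeton, 1971.

\bibitem{Neumann} B.~H.~Neumann, \emph{Some remarks on infinite groups},
J. London Math. Soc. \textbf{12} (1937), 120--127.

\bibitem{PT} V.~P.~Platonov and O.~I.~Tavgen, \emph{On the Grothendieck
problem of profinite completions of groups}, Soviet Math. Dokl. \textbf{33}
(1986), 822--825.

\bibitem{SegalShalev} D.~Segal and A.~Shalev, \emph{Groups with fractionally
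exponential subgroup growth}, J. Pure Appl. Algebra \textbf{88} (1993),
205--223.

\bibitem{Vinberg} \`E.~B.~Vinberg, \emph{Discrete linear groups generated by
reflections}, Math. USSR-Izv. \textbf{5} (1971), 1083--1119.

\end{thebibliography}

\end{document}
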